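\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\bmu}{{\bm\mu}}
\newcommand{\bnu}{{\bm\nu}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

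\title{\bf Orbital stability of modulated pulses \\ in the short-pulse equation beyond wave breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Modulated pulses (breathers) are studied in the short-pulse equation, the focusing member of the class of reduced Ostrovsky equations. Perturbations that are small in $L^2$ can break, and the resulting shocks destroy the conservation laws. We prove that every smooth modulated pulse is nevertheless orbitally stable in $L^2(\R)$ in the class of entropy solutions, with a Lipschitz bound for all times. The same holds for every isospectral family of $N$ distinct pulses whose slopes are bounded. Perturbations that are small in $H^2$ never break and remain small in $H^2$. This solves a problem posed by Johnson and Pelinovsky. The proof uses a gauge in which the Lax pair becomes an entropy--entropy flux pair, so that its curvature is given by the entropy dissipation measure. The momentum and the Jost function then combine into a Lyapunov functional that is coercive near the pulses and decreases at shocks.
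\end{abstract}

\section{Introduction}

The short-pulse equation was obtained by Sch\"afer and Wayne \cite{SW} from Maxwell's equations as a model for optical pulses that contain only a few oscillations. Its normalized form is
\begin{equation}\label{SP}
\Big(u_t-\frac12u^2u_x\Big)_x=u,\qquad x\in\R,
\end{equation}
with real $u$. The equation is integrable, and the tangent angle of the graph of $u$, as a function of arclength, solves the sine--Gordon equation in characteristic coordinates \cite{SS05}. The physical pulses are described by the modulated pulse solutions of \cite{SS06}, which are localized in space and periodic in time in a moving frame. Their nonlinear superpositions were found in \cite{Mat}.

The Cauchy problem is locally well posed in $H^s(\R)$ for $s>\frac32$ \cite{SW,SSK}. Solutions that are small in $H^2$ are global \cite{PS}, whereas steep data break in finite time \cite{LPS}. After breaking, the sine--Gordon flow produces a multi-valued profile. A single-valued continuation contains shocks and is selected by the entropy condition \cite{CdR}.

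The subject of this paper is the orbital stability of the modulated pulses. Johnson and Pelinovsky \cite{JP} proved stability of small periodic waves of the reduced Ostrovsky equations by combining conserved quantities into a Lyapunov functional. They explained why this construction fails for periodic waves of \eqref{SP}, and they left the stability of the modulated pulses, which is observed numerically, as an open problem.

Several related results are known. Alejo and Mu\~noz proved stability of breathers of the modified KdV equation, first with a Lyapunov functional \cite{AM13} and then with B\"acklund transformations \cite{AM15}. The latter method had been used for NLS solitons by Mizumachi and Pelinovsky \cite{MP}, and it was applied to sine--Gordon breathers in laboratory coordinates by Mu\~noz and Palacios \cite{MuP}. Koch and Tataru \cite{KT} proved stability of multi-solitons of the NLS equation in $H^s$ for $s>-\frac12$. For \eqref{SP} itself, long-time asymptotics were obtained by the Riemann--Hilbert method in \cite{BSZ,YF}. The results of Yang and Fan \cite{YF} include an asymptotic stability statement, for data in a weighted space with generic scattering data.

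All these arguments require an isospectral flow. For \eqref{SP} the potential of the Zakharov--Shabat problem is the curvature of the graph, so the range of \cite{KT} corresponds formally to $u\in H^s$ with $s>\frac32$. For $s<\frac32$, and in particular in the norm $L^2$ that measures the optical energy, every neighborhood of a pulse contains smooth data that break (Remark \ref{rem-break}). Once shocks are present, neither the $L^2$ norm nor the spectrum is conserved. One has to exclude that shocks slowly drain the pulse over an infinite time.

We prove that this does not happen. If the initial data are within distance $\delta$ of a smooth pulse in $L^2$, then every entropy solution stays within distance $C\delta$ of the orbit of the pulse, and its shocks dissipate at most $C\delta^2$ in total (Theorem \ref{thm-L2}). No further regularity, decay or spectral condition is imposed. The result extends to $N$ pulses, uniformly through their collisions. Global regularity and stability for perturbations that are small in $H^2$ follow from it (Theorem \ref{thm-H2}).

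The proof rests on three observations. First, the derivative $u_x$ can be removed from the spectral problem by a gauge transformation, and in the new gauge the zero-curvature equation is an entropy balance law. The change of the Jost function is then an explicit integral against the kinetic measure of Lions, Perthame and Tadmor \cite{LPT}. Second, the Darboux transformation that removes the pulses can be estimated without derivatives of $u$, because it rotates tangent vectors by less than a right angle. This gives a functional that is coercive in $L^2$. The use of the Jost function at fixed spectral points in such a functional follows Killip and Visan \cite{KV}. Third, coercivity forces the weight in the dissipation integral to be positive, so the functional decreases at shocks.

Section 2 describes the pulses and the entropy solutions, and states the main result. Section 3 states the result for classical solutions. Both theorems are proved in Section 4. Section 5 constructs entropy solutions for all data in $L^2$, and Section 6 discusses the questions that remain.

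\section{Main result for entropy solutions}

We write $\|\cdot\|_p$ for the norm of $L^p(\R)$, and $Q(u):=\|u\|_2^2$ for the momentum. The standard basis of $\C^2$ is $e_1,e_2$, and
$$
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$

\subsection{Modulated pulses}

We construct the pulses by Darboux transformations of plane curves. Such constructions are well known, see \cite{LFZ}, but we need the formulas in a particular form.

A smooth curve $\gamma=x+iu$ with arclength parameter $y\in\R$ is called \emph{admissible} if $u$ and $\gamma_y-1$ decay exponentially as $|y|\to\infty$. It need not be a graph. For $c=c_1+ic_2\in\C$ let $S(c):=c_1\sigma_3+c_2\sigma_1$ and $R(c):=c_1I+c_2J$. The spectral problem of \cite{SS05} reads
\begin{equation}\label{spec}
d\psi=\frac\lambda2S(d\gamma)\psi,\qquad \Re\lambda>0 .
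\end{equation}
It has unique solutions $\psi^-\sim e^{\lambda x/2}e_1$ as $y\to-\infty$ and $\psi^+\sim e^{-\lambda x/2}e_2$ as $y\to+\infty$. The \emph{Jost function} is $a(\lambda;\gamma):=\det(\psi^-,\psi^+)$, and its zeros are the eigenvalues. The substitution $\psi=e^{\lambda u\sigma_1/2}\varphi$ removes $du$ from \eqref{spec}:
\begin{equation}\label{gauge}
d\varphi=A(u)\varphi\,dx,\qquad
A(u):=\frac\lambda2\sigma_3e^{\lambda u\sigma_1}
=\frac\lambda2\begin{pmatrix}\cosh\lambda u&\sinh\lambda u\\-\sinh\lambda u&-\cosh\lambda u\end{pmatrix}.
\end{equation}
As $\lambda\to0^+$, the off-diagonal entries of $A(u)$ are $\mathcal O(\lambda^2)$ in $L^1$, and they enter the Volterra series for $a$ in pairs. Hence
\begin{equation}\label{small-lambda}
a(\lambda;\gamma)=1+\frac{\lambda^3}{4}\int_\gamma u^2\,dx+\mathcal O(\lambda^4).
\end{equation}

The \emph{direction} of a nonzero solution of \eqref{spec} is the point $w=(\psi_1+i\psi_2)/(\psi_1-i\psi_2)$ of the Riemann sphere $\Sph$. It satisfies
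\begin{equation}\label{riccati}
dw=\frac\lambda2\,(d\gamma-w^2d\bar\gamma),
\end{equation}
and it tends exponentially to $1$ or $-1$ at each end of the curve. We call $w$ a \emph{seed} if it goes from $-1$ to $1$, and an \emph{eigendirection} if it goes from $1$ to $-1$. An eigendirection exists exactly when $a(\lambda;\gamma)=0$, and it is then the common direction of $\psi^\pm$.

Let $\mu=|\mu|(\sin\alpha+i\cos\alpha)$ with $0<\alpha<\frac\pi2$. For $w\in\Sph$ put $\Delta:=e^{i\alpha}+e^{-i\alpha}|w|^2$ and
\begin{equation}\label{darboux}
s:=-\frac{2\sin2\alpha}{|\mu|}\frac w\Delta,\quad
r:=\frac{\bar\Delta}{|\mu|^2\Delta},\quad
\vartheta:=-4\arg\Delta,\quad
D(\lambda):=I+\lambda S(s)+\lambda^2R(r).
\end{equation}
These are smooth functions of $(\mu,w)$, also at $w=\infty$, and $|\vartheta|\le4\alpha$.

\begin{lemma}\label{lem-darboux}
Let $\gamma$ be admissible, let $w$ solve \eqref{riccati} with $\lambda=\mu$, and let $\hat\gamma=\hat x+i\hat u:=\gamma+2s$.
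\begin{itemize}
\item[(a)] The curve $\hat\gamma$ is admissible and $d\hat\gamma=e^{i\vartheta}d\gamma$. The matrix $D(\lambda)$ maps solutions of \eqref{spec} for $\gamma$ to solutions for $\hat\gamma$. It is invertible unless $\lambda\in\{\pm\mu,\pm\bar\mu\}$.
\item[(b)] The function $\hat w:=-\bar\Delta/(\Delta\bar w)$ solves \eqref{riccati} for $\hat\gamma$ with $\lambda=\mu$, and the transformation defined by $\hat w$ takes $\hat\gamma$ back to $\gamma$. The map $w\mapsto\hat w$ interchanges seeds and eigendirections.
\item[(c)] If $w$ is a seed, then $a(\lambda;\hat\gamma)=b_\mu(\lambda)a(\lambda;\gamma)$ and $\int_{\hat\gamma}\hat u^2d\hat x=\int_\gamma u^2dx+M(\mu)$, where
\begin{equation}\label{bM}
b_\mu(\lambda):=e^{4\lambda\Re\mu^{-1}}\frac{(\lambda-\mu)(\lambda-\bar\mu)}{(\lambda+\mu)(\lambda+\bar\mu)},\qquad
M(\mu):=-\frac{16}3\Re\mu^{-3}.
\end{equation}
\end{itemize}
\end{lemma}

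\begin{proof}
In the coordinates $\psi_1\pm i\psi_2$ we have $S(c)=\big(\begin{smallmatrix}0&c\\\bar c&0\end{smallmatrix}\big)$ and $R(c)={\rm diag}(c,\bar c)$. The identity $dD+\frac\lambda2DS(d\gamma)=\frac\lambda2S(d\hat\gamma)D$ is therefore equivalent to
$$
d\hat\gamma=d\gamma+2\,ds,\qquad 2\,dr=\bar s\,d\hat\gamma-s\,d\bar\gamma,\qquad \bar r\,d\hat\gamma=r\,d\gamma .
$$
Since $\mu=i|\mu|e^{-i\alpha}$, equation \eqref{riccati} gives
$$
d\Big(\frac w\Delta\Big)=\frac{i|\mu|}{2}\,\frac{1-|w|^4}{\Delta^2}\,d\gamma,\qquad
d|w|^2=\frac{i|\mu|}2\big(\bar w\bar\Delta\,d\gamma-w\Delta\,d\bar\gamma\big).
$$
The three identities follow, because $\bar\Delta^2-\Delta^2=-2i(1-|w|^4)\sin2\alpha$ and $|\mu|^2\Delta^2dr=2i\sin2\alpha\,d|w|^2$. Substitution shows that $D(\mu)$ annihilates the direction $w$. The determinant of $D$ is a real even quartic polynomial equal to $1$ at $\lambda=0$, so
$$
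\det D(\lambda)=d_+d_-,\qquad d_\pm:=(1\pm\lambda/\mu)(1\pm\lambda/\bar\mu).
$$
At $w=\pm1$ we have
\begin{equation}\label{ends}
\vartheta=0,\qquad s=\mp2\Re\mu^{-1},\qquad D(\lambda)={\rm diag}(d_\mp,d_\pm)\ \text{ in the basis } e_1,e_2 .
\end{equation}
This proves (a).

Replacing $w$ by $\hat w$ changes $(s,r)$ into $(-s,\bar r)$, and thus changes $D$ into its adjugate. Hence $\hat w$ is the direction of the range of $D(\mu)$, which by (a) is spanned by a solution for $\hat\gamma$. Since $\hat w=\mp1$ when $w=\pm1$, we obtain (b).

If $w$ is a seed, then \eqref{ends} gives $\hat\psi^\pm=e^{2\lambda\Re\mu^{-1}}d_+^{-1}D\psi^\pm$, which proves the first formula in (c). The second follows from \eqref{small-lambda}, since $b_\mu(\lambda)=1+\frac14M(\mu)\lambda^3+\mathcal O(\lambda^5)$.
\end{proof}

Let $\bmu=(\mu_1,\dots,\mu_N)$ be distinct points of the open first quadrant, with angles $\alpha_1,\dots,\alpha_N$ as above. For $p\in\Sph^N$ define recursively $w_j$ as the image of the direction $p_j$ under $D_{j-1}(\mu_j)\cdots D_1(\mu_j)$, where $s_j,\vartheta_j,D_j$ are given by \eqref{darboux} with $(\mu_j,w_j)$. The functions
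$$
F_\bmu(p):=2\sum_js_j,\qquad \Theta_\bmu(p):=\sum_j\vartheta_j
$$
are smooth in $(\bmu,p)$. By \eqref{ends}, $\Im F_\bmu$ and $\Theta_\bmu$ vanish on $\{\pm1\}^N$. If each $p_j$ is a seed for a curve $\tilde\gamma$ at $\lambda=\mu_j$, then each $w_j$ is a seed, and $N$ applications of Lemma \ref{lem-darboux} produce the curve
\begin{equation}\label{Nfold}
\gamma=\tilde\gamma+F_\bmu(p),\qquad d\gamma=e^{i\Theta_\bmu(p)}d\tilde\gamma .
\end{equation}
The \emph{$N$-pulse solutions} are obtained from the straight line $\tilde\gamma=y$:
\begin{equation}\label{pulses}
x+iU=y+F_\bmu(p),\qquad p_j=\tanh\tfrac12\big(\mu_jy+t/\mu_j+c_j\big),\qquad c\in\C^N .
\end{equation}

\begin{assumption}\label{ass}
The angles satisfy $\alpha_1+\dots+\alpha_N<\frac\pi8$.
\end{assumption}

Under this assumption $x_y=\cos\Theta_\bmu$ is bounded below by a positive constant, so \eqref{pulses} defines a smooth function $U(x,t)$. We recall why it solves \eqref{SP}. The seeds in \eqref{pulses} come from solutions of \eqref{spec} that also satisfy $\psi_t=V\psi$ at fixed $y$, where $V=\frac1{2\lambda}\sigma_3+\frac u2J$. The matrix $(D_t+DV)D^{-1}$ has no poles at $\pm\mu,\pm\bar\mu$, since the kernels of $D$ there are spanned by solutions, and it is bounded at infinity. Its expansion at $\lambda=0$ then shows that it equals $V$ with $u$ replaced by $\hat u$. Thus \eqref{pulses} satisfies the compatibility condition $\gamma_{yt}=iu\gamma_y$. This gives $x_t=-\frac12u^2$ and $u_{yt}=ux_y$, which is \eqref{SP}.

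We denote by $\M$ the set of all profiles $U(\cdot,t)$ in \eqref{pulses} with fixed $\bmu$. It is invariant under translations and under the flow. Each derivative of $U$ in $(x,t)$, including $U$ itself, is a smooth function of $p$ that vanishes on $\{\pm1\}^N$. Hence it is bounded in $L^1\cap L^\infty$ uniformly on $\M$. By Lemma \ref{lem-darboux}(c), all $U\in\M$ have the same Jost function and the same momentum,
\begin{equation}\label{a0}
a_0(\lambda):=\prod_jb_{\mu_j}(\lambda),\qquad Q_0:=\sum_jM(\mu_j).
\end{equation}

\begin{remark}
For $N=1$ and $X+iY:=\mu y+t/\mu+c$, formula \eqref{pulses} becomes
$$
x+iU=y-\frac{2\sin2\alpha}{|\mu|}\,\frac{\sinh X+i\sin Y}{\cos\alpha\cosh X+i\sin\alpha\cos Y}.
$$
This is the modulated pulse of \cite{SS06}, and $\M$ is its orbit under translations in space and time. The pulse is smooth for all times exactly when $\alpha<\frac\pi8$, so Assumption \ref{ass} covers every smooth pulse. For general $N$ the map $p\mapsto(w_1,\dots,w_N)$ is a bijection of $\Sph^N$, so the supremum of $|\Theta_\bmu|$ over the family is $4\sum\alpha_j$. Assumption \ref{ass} is therefore equivalent to the family consisting of graphs with uniformly bounded slopes.
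\end{remark}

\subsection{Entropy solutions}

We write \eqref{SP} as the balance law
\begin{equation}\label{balance}
u_t+f(u)_x=P,\qquad P_x=u,\qquad f(u):=-\tfrac16u^3 .
\end{equation}

\begin{definition}\label{def}
An entropy solution on $[0,T)$, $T\le\infty$, is a function $u\in C([0,T);L^2)\cap L^\infty_{\rm loc}((0,T);L^\infty)$ that satisfies \eqref{balance} in distributions on $\R\times(0,T)$ with some $P\in L^2_{\rm loc}$, and satisfies $\eta(u)_t+q(u)_x\le\eta'(u)P$ for every convex $\eta\in C^2$, where $q'=\eta'f'$.
\end{definition}

The defect in the entropy inequality is a positive linear function of $\eta''$. As in \cite{LPT}, there is therefore a nonnegative measure $\mm$ in the variables $(\xi,x,t)$ such that
\begin{equation}\label{kinetic}
\eta(u)_t+q(u)_x=\eta'(u)P-\int_\xi\eta''(\xi)\,d\mm\qquad\text{for all }\eta\in C^2 .
\end{equation}
If $\eta$ and $q$ also depend smoothly on $(x,t)$, their partial derivatives $\eta_t+q_x$ are added on the right. The measure does not charge time slices, because $u$ is continuous in time. If $u$ takes values in a closed interval on an open set of $(x,t)$, then over this set $\mm$ is supported where $\xi$ lies in the same interval. We write $\mm[t_1,t_2]$ for the mass of $\{t_1\le t\le t_2\}$.

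\begin{lemma}\label{lem-energy}
Let $u$ be an entropy solution and $0<t_1<t_2<T$. There is a sequence $L_n\to\infty$, which may be chosen outside any given null set, such that
\begin{equation}\label{Ln}
\int_{t_1}^{t_2}(P^2+u^2)(\pm L_n,t)\,dt\to0 .
\end{equation}
Moreover,
\begin{equation}\label{energy}
Q(u(t_2))+2\mm[t_1,t_2]=Q(u(t_1)),\qquad
\int_0^T\Big(P^2+\frac14u^4\Big)(x,t)\,dt\le Q(u(0))\quad\text{for a.e. }x .
\end{equation}
\end{lemma}

\begin{proof}
Let $G(t)$ be the unitary group with Fourier multiplier $e^{-it/k}$. The Fourier transform of \eqref{SP} for $k\ne0$ is an ordinary differential equation in $t$. Solving it and computing $P=u_t+f(u)_x$, we find
\begin{equation}\label{duhamel}
P(t)=\partial_tG(t-t_1)u(t_1)-\int_{t_1}^tG(t-\tau)f(u(\tau))\,d\tau .
\end{equation}
The last term belongs to $L^2(\R\times(t_1,t_2))$. By Plancherel's theorem in the variable $1/k$, the first term has norm $\|u(t_1)\|_2$ in $L^2_t(\R)$ for every $x$. Its norm in $L^2(t_1,t_2)$ tends to zero as $|x|\to\infty$, since this is true when the Fourier transform of $u(t_1)$ lies in the dense set $C_c^\infty(\R\setminus\{0\})$. This proves \eqref{Ln}.

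For $\eta=u^2$, identity \eqref{kinetic} reads $(u^2)_t-(P^2+\frac14u^4)_x=-2\int_\xi d\mm$. We integrate it over $(-L_n,L_n)\times(t_1,t_2)$ and over $(x,L_n)\times(t_1,t_2)$, and let $n\to\infty$. In the second case we then let $t_1\to0$ and $t_2\to T$.
\end{proof}

\subsection{The Jost function of a discontinuous profile}

System \eqref{gauge} makes sense for every $u\in L^2\cap L^\infty$.

\begin{lemma}\label{lem-jost}
Let $\lambda$ range over a compact subset of $\{\Re\lambda>0\}$, and let $u$ and $u+v$ range over a bounded subset of $L^2\cap L^\infty$. System \eqref{gauge} has unique solutions $e^{\pm\lambda x/2}\chi^\mp$ with $\chi^-(-\infty)=e_1$ and $\chi^+(+\infty)=e_2$. The functions $\chi^\pm$ are uniformly bounded, holomorphic in $\lambda$, and Lipschitz in $u$ from $L^2$ to $L^\infty$. The transfer matrix satisfies $|\mathcal T(x,x')|\le Ce^{\Re\lambda(x-x')/2}$ for $x\ge x'$. The Jost function $a(\lambda;u):=\det(\chi^-,\chi^+)$ satisfies
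\begin{equation}\label{taylor}
a(\lambda;u+v)-a(\lambda;u)=\int\det\big([A(u+v)-A(u)]\chi^-,\chi^+\big)\,dx+\mathcal O\big(\min\{\|v\|_1,\|v\|_2\}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the Banach space of trace-free complex matrix functions with diagonal entries in $L^1$ and off-diagonal entries in $L^1+L^2$. Consider the system with the matrix $\frac\lambda2\sigma_3+E$, where $E\in\mathcal X$. The equations for $\chi=\chi^-$ are
$$
\chi_1=1+\int_{-\infty}^x(E\chi)_1\,dx',\qquad \chi_2=\int_{-\infty}^xe^{-\lambda(x-x')}(E\chi)_2\,dx' .
$$
On a half-line where $E$ has small norm, they define a contraction for $\chi_1\in L^\infty$ and $\chi_2\in L^2\cap L^\infty$. Split $E=E^{(1)}+E^{(2)}$ with $E^{(1)}\in L^1$ and off-diagonal $E^{(2)}\in L^2$. Every solution of the differential equation for $\chi$ satisfies
$$
\partial_x|\chi|^2+\Re\lambda\,|\chi_2|^2\le C\big(|E^{(1)}|+|E^{(2)}|^2\big)|\chi|^2 .
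$$
This bounds the transfer matrix, $\|\chi^-\|_\infty$ and $\|\chi^-_2\|_2$ on bounded subsets of $\mathcal X$. The same argument bounds $\|\chi^+\|_\infty$ and $\|\chi^+_1\|_2$.

The functions $\chi^\pm(x)$ are holomorphic in $(\lambda,E)$, so Cauchy's estimates bound their derivatives uniformly in $x$. Differentiating in $x$ the determinant of $\chi^-$ for $E+\dot E$ and $\chi^+$ for $E$, we see that the derivative of $a$ in the direction $\dot E$ is $\int\det(\dot E\chi^-,\chi^+)dx$. It remains to take $E=A(u)-A(0)$ and to observe that $\|A(u+v)-A(u)\|_{\mathcal X}\le C\min\{\|v\|_1,\|v\|_2\}$.
\end{proof}

\subsection{The Lyapunov functional and the stability theorem}

The zeros $\mu_j$ of $a_0$ are simple. For a constant $K>0$ to be chosen later, we define
\begin{equation}\label{lyapunov}
\Lambda(u):=Q(u)-Q_0+\Re\sum_{j=1}^N\kappa_j\,a(\mu_j;u)+K\sum_{j=1}^N|a(\mu_j;u)|^2,\qquad
\kappa_j:=\frac{16}{\mu_j^4\,a_0'(\mu_j)} .
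\end{equation}
This functional vanishes on $\M$. We will show that near $\M$ it is comparable to the square of
$$
\dd(u):=\inf_{U\in\M}\|u-U\|_2,
$$
and that it does not increase along entropy solutions. This leads to our main theorem.

\begin{theorem}\label{thm-L2}
Every $u_0\in L^2(\R)$ is the initial value of an entropy solution on $[0,\infty)$. Under Assumption \ref{ass}, there exist $\delta_0,C>0$, depending only on $\bmu$, with the following property. If $\dd(u_0)<\delta\le\delta_0$, then every entropy solution on $[0,T)$ with $u(0)=u_0$ satisfies
\begin{equation}\label{main}
\dd(u(t))\le C\delta,\qquad 0\le Q(u_0)-Q(u(t))\le C\delta^2\qquad\text{for all }t\in[0,T).
\end{equation}
For $t\ge1$, the $L^\infty$ distance from $u(t)$ to $\M$ is bounded by a function of $\delta$ that tends to zero with $\delta$. For $t\geq 1$, the profile $u(t)$ also has a simple eigenvalue $\nu_j(t)=\mu_j+\mathcal O(\delta)$ for each $j$, and the total variation of $\nu_j$ on $[1,T)$ is at most $C\delta^2$.
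\end{theorem}

In particular, the eigenvalue of each pulse in a global solution converges as $t\to\infty$.

\section{Main result for classical solutions}

For $u_0\in H^2(\R)$, equation \eqref{SP} has a unique maximal solution $u\in C([0,T);H^2)$, and $T=\infty$ if the $H^2$ norm stays bounded \cite{SW,SSK}. This solution conserves the higher-order energy \cite{PS}
$$
H(u):=\int\frac{u_{xx}^2}{(1+u_x^2)^{5/2}}\,dx .
$$
Formula \eqref{duhamel} shows that $P\in L^2_{\rm loc}$. By the chain rule, $u$ is then an entropy solution with $\mm=0$.

\begin{theorem}\label{thm-H2}
Under Assumption \ref{ass}, there exist $\delta_0,C>0$ such that, if $u_0\in H^2(\R)$ and $\dist_{H^2}(u_0,\M)<\delta\le\delta_0$, then the $H^2$ solution is global and
$$
\dist_{H^2}(u(t),\M)\le C\delta\qquad\text{for all }t\in\R .
$$
\end{theorem}

\begin{remark}\label{rem-break}
Smallness in $L^2$ does not prevent breaking. Along a characteristic $\dot x=-\frac12u^2$ of a classical solution,
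$$
\frac{d}{dt}u=P,\qquad \frac d{dt}\arctan u_x=u .
$$
By \eqref{energy} and $P_x=u$, the value of $u$ on the characteristic changes by $\mathcal O(\sqrt t)$ for small $t$. Choose $x_0$ with $U(x_0)>0$, and take data with $u_0(x_0)=U(x_0)$ and $\|u_0-U\|_2\le1$. Then $u\ge\frac12U(x_0)$ on the characteristic from $x_0$ for a time independent of $u_0$. The solution therefore breaks if $u_0'(x_0)$ exceeds a fixed constant. Smooth data of this kind approach $U$ in $H^s$ for every $s<\frac32$.
\end{remark}

\section{The Lyapunov functional along entropy solutions}

Assumption \ref{ass} is in force whenever $\M$ appears. Constants depend on $\bmu$, but not on the element of $\M$ or on time.

\subsection{Coercivity}

\begin{proposition}\label{prop-coercive}
There exist $K,\eps_0,c_0,C>0$ such that, if $\|u-U\|_2\le\eps_0$ and $\|u-U\|_\infty\le\eps_0$ for some $U\in\M$, then
\begin{equation}\label{coercive}
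c_0\,\dd(u)^2\le\Lambda(u)\le C\,\dd(u)^2 .
\end{equation}
\end{proposition}

\begin{proof}
We start with the lower bound. By Lemma \ref{lem-jost}, both sides are continuous under $L^2$ convergence with an $L^\infty$ bound. Mollifying and cutting off $u$, and doubling $\eps_0$, we may assume that $u\in C_c^\infty$. No constant below depends on derivatives of $u$. Write $\dd=\dd(u)$ and $a_j=a(\mu_j;u)$.

\emph{Step 1: Removal of the pulses.}
By Lemma \ref{lem-jost} and \eqref{a0}, we have $a(\lambda;u)=a_0(\lambda)+\mathcal O(\dd)$ locally uniformly in $\lambda$. By Rouch\'e's theorem there is a simple eigenvalue $\nu_j=\mu_j+\mathcal O(\dd)$, and
\begin{equation}\label{nu}
\nu_j-\mu_j=-\frac{a_j}{a_0'(\mu_j)}\big(1+\mathcal O(\dd)\big).
\end{equation}
For small $\eps_0$, the function $\Theta:=\Theta_\bnu$ satisfies $\cos\Theta\ge c>0$ on $\Sph^N$.

Let $z_1,\dots,z_N$ be the eigendirections of the graph $\gamma$ of $u$. We apply Lemma \ref{lem-darboux} with $(\nu_N,z_N)$. By \eqref{ends}, the other eigendirections are mapped to eigendirections of the new curve, so we can continue with $\nu_{N-1},\dots,\nu_1$. We obtain the admissible curve
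\begin{equation}\label{removed}
\tilde\gamma=\tilde x+i\tilde u=\gamma+F_{(\nu_N,\dots,\nu_1)}(z_N,\dots,z_1).
\end{equation}
By Lemma \ref{lem-darboux}(b), each step is undone by a seed. We pull these seeds back to $\tilde\gamma$ with the invertible matrices $D_l(\nu_j)$, $l<j$. This gives seeds $p_j$ for $\tilde\gamma$ such that \eqref{Nfold} holds with $\bnu$ in place of $\bmu$. By Lemma \ref{lem-darboux}(c),
\begin{equation}\label{mass}
Q(u)-\sum_jM(\nu_j)=\int_{\tilde\gamma}\tilde u^2\,d\tilde x .
\end{equation}

We regard $\tilde u$ and $p$ as functions of $x$, and claim that
\begin{equation}\label{tilde-small}
\|\tilde u\|_\infty\le C\eps_0 .
\end{equation}
When $u=U$, the procedure reverses the construction of $U$, so the imaginary part of \eqref{removed} vanishes. It is therefore enough to show that the eigendirections of $u$ and of $U$ differ by $\mathcal O(\eps_0)$, uniformly in $x$. For $U$, at $\lambda=\mu_j$ and at every $x$, we have
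$$
|a_0'(\mu_j)|=\big|\det(\partial_\lambda\chi^-,\chi^+)+\det(\chi^-,\partial_\lambda\chi^+)\big|\le C\big(|\chi^-|+|\chi^+|\big).
$$
Thus at each $x$ one of the two vectors $e^{\mu_jU\sigma_1/2}\chi^\pm$, which both represent the eigendirection, has length bounded below. By Lemma \ref{lem-jost}, this vector changes by $\mathcal O(\eps_0)$ when $(\mu_j,U)$ is replaced by $(\nu_j,u)$. This proves \eqref{tilde-small}.

\emph{Step 2: Positivity of the remaining momentum.}
The curve $\tilde\gamma$ need not be a graph, so the sign of \eqref{mass} is not obvious. By \eqref{Nfold},
\begin{equation}\label{rotation}
d\tilde x=\cos\Theta\,dx+\sin\Theta\,du,\qquad d\tilde u=-\sin\Theta\,dx+\cos\Theta\,du .
\end{equation}
Together with \eqref{riccati} for the seeds, this is a closed system
$$
d(p,\tilde u)=X_0\,dx+X_1\,du,
$$
where $X_0$ and $X_1$ are smooth vector fields on $\Sph^N\times\R$ whose coefficients depend only on $p$ and $\bnu$. Since $X_1\tilde u=\cos\Theta\ge c$, every orbit of $X_1$ crosses $\{\tilde u=0\}$ exactly once, and transversally. Hence there is a smooth projection $\pi:\Sph^N\times\R\to\Sph^N$ along these orbits. There is also a smooth function $g$ with
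$$
X_1g=\tilde u^2\sin\Theta,\qquad g|_{\tilde u=0}=0 .
$$
By compactness, the derivatives of $\pi$ and $g$ are uniformly bounded for $|\tilde u|\le1$. We have $g=\frac13\tilde u^3\tan\Theta+\tilde u^4g_1$ with smooth $g_1$, and therefore $X_0g=-\tilde u^2\sin\Theta\tan\Theta+\mathcal O(|\tilde u|^3)$. The terms with $du$ cancel in
$$
\tilde u^2d\tilde x-dg=(\tilde u^2\cos\Theta-X_0g)\,dx=\tilde u^2\big(\sec\Theta+\mathcal O(|\tilde u|)\big)\,dx .
$$
The function $g$ tends to zero at both ends of the curve. For small $\eps_0$, \eqref{mass} and \eqref{tilde-small} give
\begin{equation}\label{step2}
Q(u)-\sum_jM(\nu_j)\ge\frac12\int\tilde u^2dx .
\end{equation}

\emph{Step 3: Reconstruction of a nearby pulse.}
We show that
\begin{equation}\label{step3}
\dd\le C\varrho,\qquad \varrho:=\Big(\int\tilde u^2dx\Big)^{1/2}+|\bnu-\bmu| .
\end{equation}
We may assume $\varrho\le1$. Put $\hat p:=\pi(p,\tilde u)$. Then $\dist(\hat p,p)\le C|\tilde u|$, and $d\hat p=\pi_*X_0\,dx$ because $\pi_*X_1=0$. On $\{\tilde u=0\}$ the field $X_0+\tan\Theta\,X_1$ is tangent to this set, so it equals $\pi_*X_0$ there. By \eqref{rotation}, it corresponds to $d\tilde\gamma=\sec\Theta\,dx$. In a new variable $y$, defined by $dx=\cos\Theta(\hat p)\,dy$, we therefore have
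\begin{equation}\label{pseudo}
\frac{d\hat p_j}{dy}=\frac{\nu_j}2(1-\hat p_j^2)+\mathcal O(|\tilde u|),\qquad \hat p_j(\pm\infty)=\pm1,
\end{equation}
where the error is measured in the spherical metric.

Let $k=(1-\hat p_j)/(1+\hat p_j)$. There is a point $y_j$ with $k(y_j)=e^{-i\beta_j}$ and $\beta_j\in\R$. In the disc $|k|\le1$, equation \eqref{pseudo} reads $k'=-\nu_jk+\mathcal O(|\tilde u|)$. By \eqref{tilde-small} this disc is forward invariant, and so
$$
\big|k(y)-e^{-\nu_j(y-y_j)-i\beta_j}\big|\le C\int_{y_j}^ye^{-\Re\nu_j(y-y')}|\tilde u|\,dy',\qquad y\ge y_j .
$$
The same argument applies to $1/k$ for $y\le y_j$. Set $p^\sharp_j:=\tanh\frac12\big(\mu_j(y-y_j)+i\beta_j\big)$. Replacing $\nu_j$ by $\mu_j$ in the exponentials costs $\mathcal O(|\nu_j-\mu_j|)$ in $L^2$, so Young's inequality gives $\|\dist(\hat p,p^\sharp)\|_{L^2(dy)}\le C\varrho$.

The functions $\Im F$ and $\Theta$ vanish on $\{\pm1\}^N$ for all values of the parameters, and $\dist(p^\sharp,\{\pm1\}^N)$ is bounded in $L^2(dy)$. Since $u=\tilde u+\Im F_\bnu(p)$, it follows that
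\begin{equation}\label{shadow}
\|u(x(y))-\Im F_\bmu(p^\sharp)\|_{L^2(dy)}+\|\Theta(\hat p)-\Theta_\bmu(p^\sharp)\|_{L^2(dy)}\le C\varrho,\qquad \|\Theta_\bmu(p^\sharp)\|_{L^2(dy)}\le C .
\end{equation}
Define $x^\sharp(y)$ by $dx^\sharp=\cos\Theta_\bmu(p^\sharp)\,dy$ and $x^\sharp(0)=x(0)$. By \eqref{pulses} and translation invariance, there is $U^\sharp\in\M$ with $U^\sharp(x^\sharp(y))=\Im F_\bmu(p^\sharp(y))$. The inequality $|\cos\theta_1-\cos\theta_2|\le(|\theta_1|+|\theta_2|)|\theta_1-\theta_2|$ and \eqref{shadow} give $\sup_y|x(y)-x^\sharp(y)|\le C\varrho$. Hence
$$
|U^\sharp(x(y))-U^\sharp(x^\sharp(y))|\le\int_{|x'-x(y)|\le C\varrho}|U^\sharp_x(x')|\,dx',
$$
and the right side is $\mathcal O(\varrho)$ in $L^2$. Thus $\|u-U^\sharp\|_2\le C\varrho$, which proves \eqref{step3}.

\emph{Step 4: Conclusion.}
By \eqref{bM}, \eqref{nu} and $a_j=\mathcal O(\dd)$, we have $M(\nu_j)=M(\mu_j)-\Re(\kappa_ja_j)+\mathcal O(\dd|a_j|)$. Estimates \eqref{step2} and \eqref{step3} now give
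$$
c\,\dd^2\le Q(u)-Q_0+\Re\sum_j\kappa_ja_j+C\dd\sum_j|a_j|+C\sum_j|a_j|^2 .
$$
By Young's inequality, the lower bound in \eqref{coercive} holds for a sufficiently large $K$.

The lower bound shows that each $U\in\M$ is a local minimum of $\Lambda$ in $L^2\cap L^\infty$. Let $A_j$ and $\chi_j^\pm$ denote $A$ and $\chi^\pm$ at $\lambda=\mu_j$. By \eqref{taylor}, the vanishing of the first variation means that
\begin{equation}\label{critical}
2U+\Re\sum_j\kappa_j\det\big(A_j'(U)\chi_j^-,\chi_j^+\big)=0 .
\end{equation}
Then \eqref{taylor} gives $\Lambda(u)\le C\|u-U\|_2^2$ for every $U\in\M$, which is the upper bound.
\end{proof}

\subsection{The Lax pair across shocks}

The next identity requires no smallness.

\begin{proposition}\label{prop-lax}
Let $u$ be an entropy solution, $\Re\lambda>0$ and $0<t_1<t_2<T$. Then
\begin{equation}\label{jost-evolution}
a(\lambda;u(t_2))-a(\lambda;u(t_1))=-\int_{\{t_1\le t\le t_2\}}\det\big(A''(\xi)\chi^-(x,t),\chi^+(x,t)\big)\,d\mm(\xi,x,t).
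\end{equation}
\end{proposition}

\begin{proof}
We have $A'=\lambda A\sigma_1=-\lambda\sigma_1A$, $A''=\lambda^2A$ and $A^2=\frac14\lambda^2I$. Define
$$
B(u):=\Big(\frac{u^2}2+\frac1{\lambda^2}\Big)A(u)-\frac u{\lambda^2}A'(u),\qquad \B:=B(u)-\frac\lambda2P\sigma_1 .
$$
Then $B'=-f'A'$, so $(A,-B)$ is a matrix of entropy--entropy flux pairs. Also $[A,B]=-\frac\lambda2u\sigma_1$ and $\frac\lambda2[A,\sigma_1]=A'$. From \eqref{kinetic} and $P_x=u$ we obtain
\begin{equation}\label{curvature}
\partial_tA(u)-\partial_x\B+[A(u),\B]=\mathcal F,\qquad \mathcal F:=-\int_\xi A''(\xi)\,d\mm .
\end{equation}

Write $A^t=A(u(\cdot,t))$, and let $\mathcal T^t$ be the corresponding transfer matrix. It is continuous in all variables. For $t'<t''$,
$$
\mathcal T^{t''}(L,-L)-\mathcal T^{t'}(L,-L)=\int_{-L}^L\mathcal T^{t'}(L,x)\,(A^{t''}-A^{t'})\,\mathcal T^{t''}(x,-L)\,dx .
$$
We substitute the integral of \eqref{curvature} over $(t',t'')$. This integral also shows that $\int_{t'}^{t''}\B\,dt$ has locally bounded variation in $x$, so for almost every $L$ we may integrate by parts. The right side becomes
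\begin{align*}
&\int_{t'}^{t''}\big[\B(L,t)\mathcal T^{t''}(L,-L)-\mathcal T^{t'}(L,-L)\B(-L,t)\big]dt
+\iint\mathcal T^{t'}(L,x)\,d\mathcal F\,\mathcal T^{t''}(x,-L)\\
&\qquad+\iint\mathcal T^{t'}(L,x)\big[(A^{t'}-A^t)\B-\B(A^{t''}-A^t)\big]\mathcal T^{t''}(x,-L)\,dx\,dt,
\end{align*}
where the double integrals are over $(-L,L)\times(t',t'')$. Now sum over dyadic partitions of $[t_1,t_2]$. Since $\B\in L^2_{\rm loc}$ and $u\in C([t_1,t_2];L^2)$, the sum of the last terms tends to zero with the mesh. For almost every $L$ we get
$$
\mathcal T^t(L,-L)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\big[\B(L,t)\mathcal T^t(L,-L)-\mathcal T^t(L,-L)\B(-L,t)\big]dt+\iint\mathcal T^t(L,x)\,d\mathcal F\,\mathcal T^t(x,-L).
$$

Multiply the $(1,1)$ entry by $e^{-\lambda L}$. The left side and the last term become the two sides of \eqref{jost-evolution}, with the Jost solutions of $u\mathbf 1_{(-L,L)}$ and with the integral restricted to $|x|<L$. The diagonal matrix $B(0)$ does not contribute to the boundary term. By Lemma \ref{lem-jost}, that term is therefore bounded by $C\sum_\pm\int_{t_1}^{t_2}(|u|+|P|)(\pm L,t)\,dt$, which tends to zero along the sequence in \eqref{Ln}. Since $\mm[t_1,t_2]<\infty$ and $\xi$ is bounded on the support of $\mm$ in this strip, dominated convergence completes the proof.
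\end{proof}

By \eqref{energy} and \eqref{jost-evolution}, the functions $Q(u(t))$ and $a(\mu_j;u(t))$ are continuous and have locally bounded variation for $t>0$. The chain rule gives
\begin{equation}\label{dLambda}
\Lambda(u(t_2))-\Lambda(u(t_1))=-\int_{\{t_1\le t\le t_2\}}W(\xi,x;u(t))\,d\mm,
\end{equation}
where
$$
W(\xi,x;u):=2+\Re\sum_j\Big(\kappa_j+2K\,\overline{a(\mu_j;u)}\Big)\det\big(A_j''(\xi)\chi_j^-(x),\chi_j^+(x)\big).
$$

\begin{corollary}\label{cor-weight}
There exists $\eps_1\in(0,\eps_0]$ such that $W(\xi,x;u)\ge\frac12c_0$ whenever $\|u-U\|_2$, $\|u-U\|_\infty$ and $|\xi-U(x)|$ are at most $\eps_1$ for some $U\in\M$.
\end{corollary}

\begin{proof}
By the Lipschitz bounds of Lemma \ref{lem-jost}, it is enough to show that $W(U(x_0),x_0;U)\ge c_0$ for all $U\in\M$ and $x_0\in\R$. We test \eqref{coercive} with the narrow step $v=\tau\mathbf 1_{(x_0,x_0+\tau^2)}$ and let $\tau\to0^+$. Since $\|v\|_1=\tau^3$, formulas \eqref{taylor} and \eqref{critical} give
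$$
\Lambda(U+v)=\tfrac12W(U(x_0),x_0;U)\,\tau^4+o(\tau^4).
$$
The elements of $\M$ are uniformly Lipschitz. For any $U_1\in\M$, the function $h=U+v-U_1$ thus satisfies $h(x)-h(x-\tau^2)\ge\tau-C\tau^2$ on $(x_0,x_0+\tau^2)$. Hence $\dd(U+v)^2\ge\frac12\tau^4+o(\tau^4)$, and the claim follows.
\end{proof}

\begin{remark}
For $N=1$, a computation with \eqref{darboux} gives $W(U(x),x;U)=2\cos\theta(x)$, where $\theta=\arctan U_x$. The weight thus degenerates exactly at the threshold $\alpha=\frac\pi8$. We do not use this formula.
\end{remark}

\subsection{Estimates on bounded time intervals}

Proposition \ref{prop-coercive} and Corollary \ref{cor-weight} require closeness in $L^\infty$, while $\Lambda$ controls only the $L^2$ distance. The next two lemmas close this gap. The first is a weighted version of the relative entropy estimate of Dafermos and DiPerna, see \cite{Daf}.

\begin{lemma}\label{lem-relative}
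Let $u$ be an entropy solution and let $U$ be an $N$-pulse solution. If $0\le t_1\le t\le t_1+2$ and $t<T$, then
$$
\|u(t)-U(t)\|_2^2+\mm[t_1,t]\le C\|u(t_1)-U(t_1)\|_2^2,
$$
with $C$ independent of $u$.
\end{lemma}

\begin{proof}
By continuity we may assume $t_1>0$. Let $v=u-U$ and $\Pi=P-U_t-f(U)_x$, so that $\Pi_x=v$. With $\eta=(\xi-U)^2$, identity \eqref{kinetic} becomes
$$
(v^2)_t-(\Phi+\Pi^2)_x=U_xv^2\big(U+\tfrac13v\big)-2\int_\xi d\mm,\qquad
\Phi:=\tfrac12U^2v^2+\tfrac23Uv^3+\tfrac14v^4\ge\tfrac1{36}v^4 .
$$
We integrate against the weight $\omega=1+\int_{-\infty}^xU_x^2\,dx'$. Both $\omega$ and $\omega_t$ are uniformly bounded, and the boundary terms vanish along the sequence in \eqref{Ln}. The flux contributes at most $-\frac1{36}\int U_x^2v^4dx$ to the rate of change of $\int\omega v^2dx$. This absorbs the cubic term, since $\omega|U_x||v|^3\le\frac1{36}U_x^2v^4+Cv^2$. Gronwall's inequality finishes the proof.
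\end{proof}

The second lemma is a De Giorgi estimate, a method introduced for scalar conservation laws in \cite{Sil,SeS}. The gain of integrability comes from the one-dimensional interaction identity, see \cite{GP}.

\begin{lemma}\label{lem-smoothing}
For all $R_0,\eps>0$ there exists $\delta>0$ with the following property. Let $u$ be an entropy solution with $\|u(0)\|_2\le R_0$, let $1\le t_0<T$, and let $U$ have norm at most $R_0$ in $W^{1,\infty}(\R\times(t_0-1,t_0))$. If $\|u(t)-U(t)\|_2\le\delta$ for $t_0-1\le t\le t_0$, then $\|u(t_0)-U(t_0)\|_\infty\le\eps$.
\end{lemma}

\begin{proof}
\emph{Step 1: The interaction estimate.}
Let $(\rho_i,j_i)$, $i=1,2$, be bounded and compactly supported in $\R^2$, with $\rho_i\ge0$ and $\partial_t\rho_i+\partial_xj_i\le g_i$, where $0\le g_i\in L^1$. Then
\begin{equation}\label{interaction}
\Big|\iint(\rho_1j_2-\rho_2j_1)\,dx\,dt\Big|\le4\|g_1\|_{L^1}\|g_2\|_{L^1}.
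\end{equation}
To see this, mollify the fields. The divergence $\partial_t\rho_i+\partial_xj_i$ has integral zero, so its $L^1$ norm is at most $2\|g_i\|_{L^1}$. Also $\int\rho_i\,dx\le\|g_i\|_{L^1}$ for all $t$. Integrating the time derivative of $\iint_{x<x'}\rho_1(x,t)\rho_2(x',t)\,dx\,dx'$ over $t\in\R$ gives \eqref{interaction}.

\emph{Step 2: The iteration.}
We may assume $\eps\le1$, and it suffices to obtain the bound $13\eps$. Consider boxes $\Omega=(x_*-h,x_*+h)\times(t_*-h,t_*)$ with $t_0-\frac12\le t_*\le t_0$. By \eqref{energy} and $P_x=u$, the function $b(t):=\sup_{|x-x_*|<h}|P(x,t)|$ satisfies $\int_{t_*-h}^{t_*}b\,dt\le CR_0\sqrt h$. We fix $h=h(R_0,\eps)\le\frac14$ so that this integral and the oscillation of $U$ on $\Omega$ are at most $\eps$. For a number $\ell\in[\sup_\Omega U,R_0]$ put
$$
\ell_n(t):=\ell+\eps(1-2^{-n})+\int_{t_*-h}^tb\,dt'\in[\ell,\ell+2\eps],\qquad v_n:=(u-\ell_n)_+ .
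$$
Since $P\le\ell_n'$ in $\Omega$, the entropy inequalities give $\partial_t\rho_i+\partial_xj_i\le0$ in $\Omega$ for
$$
\rho_1=v_n,\quad j_1=\int_0^{v_n}f'(\ell_n+\xi)\,d\xi,\qquad
\rho_2=\tfrac12v_n^2,\quad j_2=\int_0^{v_n}\xi f'(\ell_n+\xi)\,d\xi .
$$
A computation gives $\rho_1j_2-\rho_2j_1=-\frac1{24}v_n^4\,(u+\ell_n)$. Because $f$ has an inflection point, this expression can change sign. We therefore assume one of the conditions
$$
\text{(A)}\quad \ell\ge0,\qquad\qquad
\text{(B)}\quad \ell+2\eps<0\ \text{ and }\ u\le\tfrac12|\ell+2\eps|\ \text{ in }\Omega .
$$
In either case $u+\ell_n$ has a fixed sign on $\{v_n>0\}$, and $|u+\ell_n|\ge\frac13v_n$ there.

Let $\Omega_n$ be the box with $h$ replaced by $\frac h2(1+2^{-n})$, and let $Y_n:=\iint_{\Omega_n}v_n^5$. We multiply the fields for $v_{n+1}$ by a cutoff that equals $1$ on $\Omega_{n+1}$ and vanishes on the sides and the bottom of $\Omega_n$, and extend them by zero. The jump at $t=t_*$ contributes a nonpositive measure to the divergence. By \eqref{interaction},
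$$
Y_{n+1}\le C4^n\iint_{\Omega_n}(v_{n+1}+v_{n+1}^3)\ \iint_{\Omega_n}(v_{n+1}^2+v_{n+1}^4),\qquad C=C(R_0,\eps).
$$
For $n=0$ we use $v_1\le|u-U|$, the bound on $u^4$ in \eqref{energy}, and the Cauchy--Schwarz inequality, and obtain $Y_1\le C\delta$. For $n\ge1$ we use that $v_n\ge2^{-n-1}\eps$ where $v_{n+1}>0$, and obtain $Y_{n+1}\le C2^{9n}Y_n^2$. If $\delta$ is small, then $Y_n\to0$. Thus $u\le\ell+2\eps$ in the box of size $h/2$.

\emph{Step 3: Choice of the level.}
Case (A) with $\ell=\max\{\sup_\Omega U,0\}$ gives $u\le\max\{U,0\}+3\eps$ for $t_0-\frac12<t<t_0$. Now take a box with $t_*=t_0$. If $\sup_\Omega U>-8\eps$, this bound implies $u\le U+13\eps$ in $\Omega$. Otherwise $u\le3\eps$ in $\Omega$, so (B) holds with $\ell=\sup_\Omega U$, and $u\le U+3\eps$ in the smaller box. By continuity in time, $u(t_0)\le U(t_0)+13\eps$. The lower bound follows from the symmetry $u\mapsto-u$.
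\end{proof}

\subsection{Proof of Theorem \ref{thm-L2}}

Existence is proved in Section 5. For $t\le2$, the bounds \eqref{main} follow from Lemma \ref{lem-relative} and \eqref{energy}. We may assume $T>1$.

Let $C_1\ge1$ be a constant to be chosen, and suppose that an integer $n\in[0,T-1)$ satisfies
\begin{equation}\label{induction}
\dd(u(n))<C_1\delta .
\end{equation}
Choose an $N$-pulse solution $U$ with $\|u(n)-U(n)\|_2<C_1\delta$. If $C_1\delta$ is small enough, Lemmas \ref{lem-relative} and \ref{lem-smoothing} give
$$
\|u(t)-U(t)\|_2\le\eps_1,\qquad\|u(t)-U(t)\|_\infty\le\eps_1,\qquad t\in I_n:=[n+1,n+2]\cap[0,T).
$$
Thus \eqref{coercive} holds on $I_n$. Since $U$ is continuous, the part of $\mm$ with $t\in I_n$ is carried by the set $\{|\xi-U(x,t)|\le\eps_1\}$. By \eqref{dLambda} and Corollary \ref{cor-weight},
\begin{equation}\label{decrease}
\Lambda(u(t_2))+\tfrac12c_0\,\mm[t_1,t_2]\le\Lambda(u(t_1))\qquad\text{for }t_1\le t_2\text{ in }I_n .
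\end{equation}

Condition \eqref{induction} holds for $n=0$. Lemma \ref{lem-relative} and the upper bound in \eqref{coercive} then give $\Lambda(u(1))\le C_2\delta^2$, where $C_2$ does not depend on $C_1$. We choose $C_1>\max\{1,\sqrt{C_2/c_0}\}$, and then choose $\delta_0$ small. If \eqref{induction} holds for $0,1,\dots,n$, then adding the inequalities \eqref{decrease} gives
$$
c_0\,\dd(u(t))^2+\tfrac12c_0\,\mm[1,t]\le C_2\delta^2\qquad\text{for }t\in[1,n+2]\cap[0,T).
$$
In particular, \eqref{induction} holds for $n+1$. By induction the last estimate holds for all $t\in[1,T)$. Together with \eqref{energy}, it proves \eqref{main}. The statement about the $L^\infty$ distance follows from Lemmas \ref{lem-relative} and \ref{lem-smoothing}.

The eigenvalues $\nu_j(t)$ exist by Rouch\'e's theorem, as in \eqref{nu}, and $|a(\lambda;u(t))|\ge c|\lambda-\nu_j(t)|$ in a fixed neighborhood of $\mu_j$. Proposition \ref{prop-lax} with $\lambda=\nu_j(t_1)$ gives $|\nu_j(t_2)-\nu_j(t_1)|\le C\mm[t_1,t_2]$. The total variation is therefore at most $C\delta^2$. \qed

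\subsection{Proof of Theorem \ref{thm-H2}}

Let $\theta$ be the tangent angle of the graph of $u$. The substitution $\psi=e^{\theta J/2}\tilde\psi$ turns \eqref{spec} into the Zakharov--Shabat system in the arclength $y$, with potential $\frac12\theta_y$. We also have $H(u)=\int\theta_y^2dy$. The classical trace formula for Schwartz potentials \cite{FT} states in our notation that
\begin{equation}\label{trace}
H(u)\ge8\sum_{a(\lambda;u)=0}\Re\lambda,
\end{equation}
with equality if $|a|=1$ on the imaginary axis. Eigenvalues occur in conjugate pairs. By \eqref{a0}, we have $H=16\sum_j\Re\mu_j$ on $\M$.

Consider the functional
$$
\tilde H(u):=H(u)-16\sum_j\Re\Big(\mu_j-\frac{a(\mu_j;u)}{a_0'(\mu_j)}\Big).
$$
It vanishes on $\M$, and by Proposition \ref{prop-lax} it is conserved by $H^2$ solutions. For $U\in\M$ and $v\in C_c^\infty$, formulas \eqref{trace} and \eqref{nu} give $\tilde H(U+\tau v)\ge-C\tau^2$ for small real $\tau$. Hence the first variation of $\tilde H$ at $U$ vanishes.

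Let $v$ range over a bounded subset of $H^2$. Taylor's formula and \eqref{taylor} give
$$
\tilde H(U+v)=\int\frac{v_{xx}^2}{(1+(U_x+v_x)^2)^{5/2}}\,dx+\mathcal O\big(\|v_x\|_2\|v_{xx}\|_2+\|v\|_{H^1}^2\big).
$$
Since $\|v_x\|_2^2\le\|v\|_2\|v_{xx}\|_2$, we obtain
\begin{equation}\label{garding}
c\|v_{xx}\|_2^2-C\|v\|_2^2\le\tilde H(U+v)\le C\|v\|_{H^2}^2 .
\end{equation}
In particular, $\tilde H(u(t))=\tilde H(u_0)\le C\delta^2$. By Theorem \ref{thm-L2}, at each time of existence there is $U\in\M$ with $\|u(t)-U\|_2\le C\delta$. As long as $\dist_{H^2}(u(t),\M)\le1$, estimate \eqref{garding} yields $\|u(t)-U\|_{H^2}\le C\delta$. For small $\delta_0$, continuity in time shows that this bound holds on the whole interval of existence, so the solution is global forward in time. Negative times are covered by the symmetry $(x,t)\mapsto(-x,-t)$. The reflected profiles of $\M$ belong to $\M$, because the substitution $w\mapsto-w$ in \eqref{darboux} gives $F_\bmu(-p)=-F_\bmu(p)$, and $w\mapsto1/w$ gives $F_\bmu(1/p)=\overline{F_\bmu(p)}$. \qed

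\section{Existence of entropy solutions for square-integrable data}

Entropy solutions were constructed in \cite{CdR} for bounded data with additional integrability and mean-value conditions. Here we prove the existence statement of Theorem \ref{thm-L2} for all of $L^2$.

First let $u_0\in C_c^\infty(-L_0,L_0)$. For $L>L_0$, take a cutoff $\omega_L\in C_c^\infty$ equal to $1$ on $[-L,L]$, and consider
$$
u_t+f(u)_x=\omega_LP,\qquad P=-\int_x^\infty u\,dx' .
$$
The map $u\mapsto\omega_LP$ is linear and bounded from $L^1$ to $L^1\cap L^\infty$. Kruzhkov's $L^1$ estimate \cite{Kr,Daf} and the contraction principle give a unique global entropy solution of this problem. It is continuous in $L^1$ and bounded on bounded time intervals.

Since $f'\le0$, the $L^1$ estimate also holds on each half-line $(x,\infty)$. By Gronwall's inequality, the solution vanishes for $x>L_0$, and its restriction to $x>-L$ does not change when $L$ is increased. Letting $L\to\infty$, we obtain a locally bounded solution of \eqref{balance} that satisfies the entropy inequalities and is continuous in $L^2_{\rm loc}$. Integrating the inequality for $\eta=u^2$ over $(x,\infty)$ gives
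\begin{equation}\label{apriori}
Q(u(t))+2\mm[0,t]\le Q(u_0),\qquad \int_0^\infty\Big(P^2+\frac14u^4\Big)(x,t)\,dt\le Q(u_0)\quad\text{for a.e. }x .
\end{equation}

These are the only properties used in the proof of Lemma \ref{lem-smoothing}. We apply that lemma with $U=0$ and $R_0=\eps=1$ to the rescaled solution $\beta^{-1}u(\beta x,t/\beta)$, whose $L^2$ norm is at most $\beta^{-3/2}\|u_0\|_2$. The result is
\begin{equation}\label{sup}
\|u(t)\|_\infty\le\max\big\{t^{-1},\,C\|u_0\|_2^{2/3}\big\},\qquad t>0 .
\end{equation}
The same argument proves \eqref{sup} for every entropy solution.

Now let $u_0\in L^2$, choose $u_0^n\in C_c^\infty$ with $u_0^n\to u_0$ in $L^2$, and let $(u^n,P^n)$ be the solutions just constructed. By \eqref{kinetic}, \eqref{apriori} and \eqref{sup}, each sequence $\eta(u^n)_t+q(u^n)_x$ is locally bounded in $\{t>0\}$, both in the space of measures and in $W^{-1,\infty}$. The flux $f$ is not affine on any interval. By the compensated compactness theorem of Murat and Tartar \cite{Tar,Daf}, a subsequence of $u^n$ converges almost everywhere to a function $u$. We may also assume that $P^n\rightharpoonup P$ in $L^2_{\rm loc}$. Equation \eqref{balance} and the entropy inequalities pass to the limit.

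It remains to prove continuity in time. By \eqref{balance} and \eqref{apriori}, the functions $u^n$ are equicontinuous on $[0,\infty)$ with values in distributions. Hence $u$ is weakly continuous in $L^2$, with $u(0)=u_0$ and $\|u(t)\|_2\le\|u_0\|_2$. This gives strong continuity at $t=0$.

For almost every $t_1>0$, the sequence $u^n(t_1)$ converges in $L^1_{\rm loc}$. We apply Kruzhkov's local estimate from time $t_1$ to $u^n$ and $u^n(\cdot+h)$, whose sources differ by at most $|h|\,\|u^n(t)\|_\infty$. It gives a modulus of continuity in $x$, in $L^1_{\rm loc}$, that is uniform in $n$ and locally uniform in $t\ge t_1$. Thus $u\in C((0,\infty);L^2_{\rm loc})$. This continuity suffices for the proof of Lemma \ref{lem-energy}, which shows that $Q(u(t))$ is continuous for $t>0$. Therefore $u\in C([0,\infty);L^2)$, and the proof of Theorem \ref{thm-L2} is complete. \qed

\section{Discussion}

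The functional \eqref{lyapunov} follows the principle used in \cite{JP}: conserved quantities are combined so that the wave becomes an unconstrained minimizer. Here the quantities are defined for discontinuous profiles, and their failure to be conserved at shocks has a sign once they are combined. Corollary \ref{cor-weight} derives this sign from coercivity alone. The argument may therefore apply to other integrable balance laws whose Lax pair can be written in terms of entropies.

Our results have three limitations. First, we have not proved uniqueness of entropy solutions for general $L^2$ data, although Theorem \ref{thm-L2} holds for all of them. Second, if $N\ge2$ and $\sum\alpha_j\ge\frac\pi8$, particular $N$-pulse solutions may still be smooth, for instance separating pulses after their collision. Their stability would require control of the positions of the pulses in addition to the distance to $\M$. Third, we do not prove asymptotic stability. Local convergence to a single pulse cannot be expected for all small perturbations, because the velocity $-|\mu|^{-2}$ depends only on $|\mu|$, so a second pulse of small momentum can travel with the first forever.

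Finally, Proposition \ref{prop-lax} and the bound \eqref{sup} hold for data of any size. Since the total mass of $\mm$ is finite, the Jost function of every global entropy solution converges as $t\to\infty$, locally uniformly in $\Re\lambda>0$. It would be interesting to know whether every entropy solution resolves into radiation and the pulses given by the zeros of this limit.

\end{document}
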